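\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\theenumi}
\renewcommand{\theenumi}{(\roman{enumi})}

\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\R{\mathbf{R}}
\def\F{\mathbf{F}}
\def\N{\mathbf{N}}
\def\x{\mathbf{x}}
\def\O{\mathcal{O}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cG{\mathcal{G}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cR{\mathcal{R}}
\def\cS{\mathcal{S}}
\def\k{\Bbbk}
\def\m{\mathfrak{m}}
\def\p{\mathfrak{p}}
\def\q{\mathfrak{q}}
\def\f{\mathrm{f}}
\def\ur{\mathrm{ur}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sel}{Sel}
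\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\tr}{tr}

\title[Stable positive rank in nilpotent number fields]
{Elliptic curves of stable positive rank\\ in nilpotent number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every Galois number field $L$ with nilpotent Galois group there are
infinitely many elliptic curves $E$ over $\Q$ with $\rk E(L)=\rk E(\Q)>0$. The degree
and the ramification of $L$ are arbitrary, and no conjecture is assumed. The curves lie
in a family with a point of order $3$ and a point of infinite order. We exclude all
nontrivial representations of $\Gal(L/\Q)$ from the Mordell-Weil group at once, by a
descent via $3$-isogeny followed by a second descent. Both descents are controlled by
the Frobenius classes of five primes in a linear pattern.
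\end{abstract}

\maketitle

\section{Introduction and main results}

In this paper we construct elliptic curves over $\Q$ that have infinitely many rational
points, and whose rank does not grow in a number field given in advance.

\begin{thm}
\label{nilp}
Suppose $L$ is a finite Galois extension of $\Q$ with nilpotent Galois group. Then there
are infinitely many elliptic curves $E/\Q$, with distinct $j$-invariants, such that
$$
\rk E(L)=\rk E(\Q)>0.
$$
\end{thm}

The conclusion passes to subfields of $L$, so it holds for example for every tower of
quadratic extensions of $\Q$. We will prove the following more general statement.

\begin{thm}
\label{main}
The conclusion of Theorem \ref{nilp} holds whenever $\Gal(L/\Q)$ is the direct product of
a $3$-group and a group of order prime to $3$.
\end{thm}

\subsection{Controlling the rank over two fields}
Let $L/K$ be an extension of number fields. Poonen \cite{poonen} showed that $\O_K$ is
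diophantine over $\O_L$ if some elliptic curve has rank one over both $K$ and $L$, and he
asked whether such curves exist. Any common positive rank is enough \cite{shlap}. This
leads to the question whether every $L/K$ admits an elliptic curve $E/K$ with
$\rk E(L)=\rk E(K)>0$.

Mazur and Rubin \cite[Theorem 1.13]{MR} found such a curve when $L/K$ is cyclic of prime
degree, assuming part of the Shafarevich-Tate conjecture. They also observed
\cite[Remark 7.7]{MR} that for certain biquadratic extensions, root numbers force the
common rank to be even. For such fields the point of infinite order cannot come from a
parity argument, even if Shafarevich-Tate groups are known to be finite.

Unconditional results for quadratic extensions are due to Koymans and Pagano \cite{KP},
to Alp\"oge, Bhargava, Ho and Shnidman \cite{ABHS}, who use abelian varieties, and to
Zywina \cite{zywina}, who obtains an elliptic curve of stable rank one for every
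quadratic extension. Quadratic extensions suffice for Hilbert's Tenth Problem over rings
of integers, because one may pass through intermediate fields and change the curve at
each step. (For the recent work on Hilbert's Tenth Problem over the fields themselves,
see \cite{openai,BB}.) That procedure does not produce a single curve for $L/K$.

Theorem \ref{nilp} answers the question for all nilpotent extensions of $\Q$, including
those for which the rank is forced to be even. We do not settle it in general, and we do
not compute the common rank. Our restriction on the Galois group is used in \S\ref{reps}
and \S\ref{local}. We work over $\Q$ because we need linear patterns of primes with
nonabelian Frobenius conditions \cite{FKT}, and Kai's theorem \cite{kai} over general
number fields allows only congruence and sign conditions.

\subsection{Some remarks about the proof}
Put $G=\Gal(L/\Q)$. We follow the plan of \cite{KP}: take a family of curves with a
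visible point whose discriminant is a product of linear forms, and ask that each form be
a fixed integer times a prime. The fixed integers are built from auxiliary primes chosen
with the Chebotarev theorem, as in \cite{MR}. There are three new difficulties.

First, an auxiliary prime changes the Selmer groups of all the representations of $G$ at
once, and representations that are congruent modulo $3$ have the same residual
constituents. However, a prime with Frobenius $g$ also detects the $g$-invariants in
characteristic zero. We show that suitable configurations of such primes can imitate an
arbitrary endomorphism of each representation separately (Proposition \ref{algebra}).

Second, the Selmer groups involve cubic residue symbols in $L$ between the variable
primes, and no theorem on prime patterns controls those. We choose the auxiliary primes
so that these symbols drop out (Propositions \ref{realize} and \ref{first}).

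Third, the descent via $3$-isogeny need not be sharp, for instance when $\sqrt{-3}\in L$.
We therefore let it leave a space of even dimension, and then make the Cassels-Tate
pairing on that space nondegenerate. This is done by multiplying the Frobenius of one
variable prime by commutators, which disturbs no congruence condition. Governing a second
descent by Frobenius elements in central extensions is an idea found in \cite{smith} and
\cite{harpaz}, and the linearity of the pairing in the extension class is studied in
\cite{MS}.

\subsection{Layout of the paper}
The representation theory is in \S\ref{reps}, and the local conditions are computed in
\S\ref{local}. We introduce the family of curves in \S\ref{family}. The first descent is
carried out in \S\ref{descent1}, and Cassels-Tate pairings are compared in
\S\ref{descent2}. Theorem \ref{main} is proved in \S\ref{proof}.

From now on $G=\Gal(L/\Q)=P\times H$, where $P$ is a $3$-group and $3\nmid|H|$. Adjoining
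$\sqrt{-3}$ preserves this hypothesis, so we assume $\mu_3\subset L$. Let $\omega$ be the
character of $G$ on $\mu_3$, and $c\in G$ a complex conjugation. We write $X^g$ and $X_g$
for invariants and coinvariants, and $\dim$ means $\dim_{\F_3}$.

\section{Separating the representations of $G$}
\label{reps}

Fix normal subgroups $1=P_0\subset P_1\subset\cdots\subset P_n=P$ of $P$ with successive
indices $3$. The following lemma refines Roquette's description \cite{roquette} of the
rational representations of $P$.

\begin{lem}
\label{blocks}
Let $W$ be an irreducible $\Q_3[P]$-module. There are successively finer decompositions
$W=\bigoplus_{x\in X_i}W_x$, for $0\le i\le n$, each permuted transitively by $P$, with
the following properties. Let $Q_x$ be the stabilizer of $W_x$, and $K_x$ the kernel of
the action of $P_i\cap Q_x$ on $W_x$.
\begin{enumerate}
\item The group $(P_i\cap Q_x)/K_x$ is cyclic and acts freely on $W_x-\{0\}$.
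\item The groups $K_x$, for $x\in X_i$, are distinct. If $y\in X_{i+1}$ and
$W_y\subset W_x$, then $K_y\cap P_i=K_x$.
\item If $x\in X_i$ and $h\in P_{i+1}\cap Q_x$, then $W_x^h$ is a sum of spaces $W_y$
with $y\in X_{i+1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Begin with the trivial decomposition, and suppose $X_i$ is constructed. For $x\in X_i$
the group $Q_x$ acts irreducibly on $W_x$. Let $C\subset R$ be the images of
$P_i\cap Q_x$ and $P_{i+1}\cap Q_x$ in $\mathrm{GL}(W_x)$. Then $[R:C]\le3$. A nontrivial
characteristic subgroup of $R$ is normalized by $Q_x$, so it fixes no nonzero vector. If
$R$ is cyclic, it therefore acts freely, and we leave $W_x$ undivided.

Otherwise $R$ is a noncyclic $3$-group with a cyclic subgroup of index $3$, so its
elements of order dividing $3$ form a characteristic subgroup $(\Z/3\Z)^2$. Hence $W_x$
is the direct sum of the spaces $W_x^D$, where $D$ runs through the subgroups of order
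$3$ of $R$. We take the nonzero ones as the new summands. By irreducibility $Q_x$
permutes them transitively. If $h\in R$ fixes a nonzero vector, then so does $h^3\in C$,
so $h^3=1$. This gives (iii). It also shows that the stabilizer of $W_x^D$ in $R$ acts on
$W_x^D$ with kernel $D$, and freely modulo $D$. A $3$-group acting freely is cyclic, so
(i) holds. Finally (ii) follows from $D\cap C=1$.
\end{proof}

Write $\Xi_W=X_n$, and let $\Xi$ be the disjoint union of the $\Xi_W$ over all
irreducible $W$. If $\xi\in\Xi_W$, then $Q_\xi$ is the normalizer of $K_\xi$ by (ii), and
$W=\Ind_{Q_\xi}^P\Q_3(\chi)$ for a faithful character $\chi$ of $Q_\xi/K_\xi$. So $K_\xi$
determines $W$, and the map $\xi\mapsto K_\xi$ is injective on $\Xi$. Put $\O=\Z_3[\chi]$
and let $\pi$ be a uniformizer of $\O$, with $\pi=3$ if $W$ is trivial. Then
\begin{equation}
\label{room}
\text{$(\zeta-1)\pi$ divides $3$, for every root of unity $\zeta\ne1$ of $3$-power order
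in $\O$.}
\end{equation}

Every irreducible $\Q_3[G]$-module has the form $V=W'\otimes W$, where $W'$ is an
irreducible $\Q_3[H]$-module. Let $\Lambda'$ be an $H$-stable lattice in $W'$. Then
$Z'=\Lambda'/3\Lambda'$ is a simple $\F_3[H]$-module, and $\End_H(\Lambda')$ is an
unramified extension of $\Z_3$, whose residue field we call $\k$. Define
$$
\Lambda=\Lambda'\otimes\Ind_{Q_\xi}^P\O(\chi),\qquad
Z=\Lambda/\pi\Lambda=Z'\otimes\F_3[\Xi_W].
$$
We suppress the dependence of $\O$, $\k$, $\Lambda$ and $Z$ on $V$. The dual of $\Lambda$
is the lattice attached to $V^*$, so the module attached to $V^*$ is
$Z^\vee=\Hom(Z,\F_3)$. Fix a generator $z_V=z'\otimes\xi$ of the $\F_3[G]$-module $Z$.

For $g\in G$, let $\alpha_g(Z)\subset Z^g$ be the image of $\Lambda^g$, and let
$\beta_g(Z)$ be the quotient of $Z_g$ by the image of the torsion of $\Lambda_g$. These
are $\k$-vector spaces of the same dimension. We put $d_g(V)=\dim\alpha_g(Z)$, so
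$d_g(V)=d_g(V^*)$. By \eqref{room}, the torsion of $\Lambda_g$ is killed by $3/\pi$.

If $g\in P$, call the $\langle g\rangle$-orbit of $\xi\in\Xi$ {\em active} if
$g^f\in K_\xi$, where $f$ is the length of the orbit. Then $\alpha_g(Z)$ is $Z'$ tensored
with the span of the sums over active orbits, and $\beta_g(Z)$ is $Z'$ tensored with the
free $\F_3$-module on the set of active orbits.

\begin{defn}
A {\em regular matrix} is a square matrix $C$ over $\F_3[G]$, together with labels
$g_1,\ldots,g_m\in P$ for its rows and the same labels for its columns, such that the
induced map
$$
C:\textstyle\bigoplus_i\alpha_{g_i}(Z)\longrightarrow\bigoplus_i\beta_{g_i}(Z)
$$
is an isomorphism for every $V$. Let $\cR\subset\prod_V\End_\k(Z)$ be the set of
operators $bC^{-1}a$, where $C$ is regular, $a$ is a column over $\F_3[G]$, and $b$ is a
row over $\F_3[G]$.
\end{defn}

\begin{prop}
\label{algebra}
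We have $\cR=\prod_V\End_\k(Z)$.
\end{prop}

\begin{proof}
The first part is the usual calculus of rational closures \cite{cohn}. The set $\cR$
contains the image of $\F_3[G]$. It is closed under sums and products, as one sees from
the matrices
$$
\begin{pmatrix}C_1&0\\0&C_2\end{pmatrix},\qquad
\begin{pmatrix}C_1&-a_1b_2\\0&C_2\end{pmatrix}.
$$
Suppose $g\in P$, and $u=bC^{-1}a\in\cR$ induces an isomorphism
$\alpha_g(Z)\to\beta_g(Z)$ for every $V$. Then
$\bigl(\begin{smallmatrix}0&b\\-a&C\end{smallmatrix}\bigr)$, with first label $g$, is
regular. The upper left entry of its inverse shows that $\cR$ contains the composite
\begin{equation}
\label{inverse}
Z\longrightarrow\beta_g(Z)\xrightarrow{\;u^{-1}\;}\alpha_g(Z)\longrightarrow Z.
\end{equation}

By an $i$-class we mean a fiber of the map $\xi\mapsto K_\xi\cap P_i$ on $\Xi$. We show
by induction that $\cR$ contains the projection onto each $i$-class. This is clear for
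$i=0$. Assume it for $i$, and fix $g\in P_{i+1}$.

Suppose the orbit of $\xi\in\Xi_W$ is active, and let $h$ be a power of $g$ that
preserves the $i$-class of $\xi$. By Lemma \ref{blocks}(ii), $h$ preserves the summand
$W_x\supset W_\xi$ with $x\in X_i$. Since the orbit is active, some vector in $W^g$ has a
nonzero component in $W_\xi$. Its component in $W_x$ is fixed by $h$. By Lemma
\ref{blocks}(iii) we get $W_\xi\subset W_x^h$, so $h\in K_\xi$.

Now choose one $i$-class from each $\langle g\rangle$-orbit of $i$-classes, and let
$u\in\cR$ be the projection onto their union. By the last paragraph this union meets each
active orbit exactly once. So $u$ induces isomorphisms $\alpha_g(Z)\to\beta_g(Z)$, and
\eqref{inverse} sends $\xi$ to the sum over its orbit if the orbit is active, and to $0$
if not. Precede \eqref{inverse} by the projection onto the $i$-classes preserved by $g$.
By the last paragraph again, the result is the projection onto $\{\xi:g\in K_\xi\}$. As
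$g$ varies these sets separate the $(i+1)$-classes, which completes the induction.

Taking $i=n$, we see that $\cR$ contains the projection onto each $\xi\in\Xi$. These and
$P$ generate $\prod_W\End(\F_3[\Xi_W])$, and $\F_3[H]=\prod_{W'}\End_\k(Z')$.
\end{proof}

\section{Local conditions}
\label{local}

Consider an elliptic curve
$$
E=E_{a,b}:\ y^2+axy+by=x^3,
$$
of discriminant $b^3(a^3-27b)$. The point $(0,0)$ has order $3$ and gives an exact
sequence
\begin{equation}
\label{ext}
0\longrightarrow\Z/3\Z\longrightarrow E[3]\longrightarrow\mu_3\longrightarrow0.
\end{equation}
The $3$-division polynomial is $x(3x^3+a^2x^2+3abx+3b^2)$. So the three splittings of
\eqref{ext} are given by the points with
\begin{equation}
\label{split}
x=3b/(d-a),\qquad d^3=a^3-27b.
\end{equation}

Let $T$ be the $3$-adic Tate module of $E$. Fix $V$ as in \S\ref{reps}, put
$N=T\otimes\Lambda$, and let $N'$ be the kernel of $N\to Z(1)=Z\otimes\mu_3$. Then
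$N/\pi N=E[3]\otimes Z$ and $N'/\pi N=Z$. For a lattice in $N\otimes\Q_3$, we write
$H^1_\f$ for the inverse image of the Bloch-Kato subspace \cite{BK}. At a place $v\ne3$
this is all of $H^1$, which is finite. Define
\begin{align*}
\cL_v(V)&=\text{the image of $H^1_\f(\Q_v,N)$ in $H^1(\Q_v,Z(1))$},\\
\cM_v(V)&=\text{the image of $H^1_\f(\Q_v,N)$ in $H^1(\Q_v,E[3]\otimes Z)$},\\
\cL'_v(V)&=\text{the image of $H^1_\f(\Q_v,N')$ in $H^1(\Q_v,Z)$}.
\end{align*}
By the standard properties of these groups (\cite[Proposition 3.8]{BK},
\cite[Chapter I]{rubin}), $\cL'_v(V)$ is the inverse image of $\cM_v(V)$, and
$\cL'_v(V)$ is the orthogonal complement of $\cL_v(V^*)$. If $v\ne3$ is a prime of good
reduction unramified in $L$, then all three are the unramified subgroups.

Let $\Sel(V)\subset H^1(\Q,Z(1))$ and $\Sel'(V)\subset H^1(\Q,Z)$ be the Selmer groups
defined by the $\cL_v(V)$ and the $\cL'_v(V)$. Put
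$$
h_0=\dim Z^G,\qquad h_1=\dim Z(1)^G,\qquad e_v(V)=\dim\cL_v(V)-\dim H^0(\Q_v,Z(1)).
$$
Thus $h_0=1$ if $W'$ is trivial, $h_1=1$ if $W'=\omega$, and they are $0$ otherwise. The
Greenberg-Wiles formula \cite[Theorem 2.19]{DDT} reads
\begin{equation}
\label{GW}
\dim\Sel(V)-\dim\Sel'(V^*)=h_1-h_0+\textstyle\sum_ve_v(V).
\end{equation}

\begin{lem}
\label{criterion}
Suppose that $\dim\Sel'(V)\le h_0+h_1$ and that the map $H^1_\f(\Q,N)\to\Sel(V)$ is zero.
Then neither $V$ nor $V^*$ occurs in $E(L)\otimes\Q_3$.
\end{lem}

\begin{proof}
Multiplication by $\pi$ factors as
\begin{equation}
\label{factor}
H^1_\f(\Q,N)\longrightarrow H^1_\f(\Q,N')\longrightarrow H^1_\f(\Q,N).
\end{equation}
The two kernels have dimensions $h_0$ and $h_1$, and the two cokernels inject into
$\Sel'(V)$ and $\Sel(V)$. The $\O$-rank of $H^1_\f(\Q,N)$ is the total dimension of the
cokernels minus that of the kernels, so it is zero. Hence $(E(L)\otimes V)^G=0$. The
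representation $E(L)\otimes\Q_3$ is self-dual, so the lemma follows.
\end{proof}

\begin{lem}
\label{forced}
Suppose $V$ is nontrivial.
\begin{enumerate}
\item If $h_0=1$, there is a nonzero class in $H^1(G,Z)$ that lies in $\cL'_v(V)$ for
every $v$ and every $E_{a,b}$ over $\Q_v$.
\item If \eqref{ext} does not split over $L$, then $\dim\Sel'(V)\ge h_0+h_1$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose $h_0=1$, so $W$ is nontrivial and $\pi^2\mid3$. Let $e\in T$ lift $(0,0)$, and
let $\lambda\in\Lambda$ lift $\sum\xi\in Z^G$. The coboundary of $e\otimes\pi^{-1}\lambda$
takes values in $N'$, and defines a torsion class. Modulo $\pi N$ it is
$\sigma\mapsto(\sigma\lambda-\lambda)/\pi$. Under Shapiro's isomorphism
$H^1(G,Z)=\Hom(Q_\xi,\F_3)$ this is the nonzero character $(\chi-1)/\pi$. This proves
(i), and (ii) when $h_0=1$.

If $h_1=1$ and \eqref{ext} does not split over $L$, then $H^0(\Q,E[3]\otimes Z)=Z^G=0$,
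so $H^1_\f(\Q,N)$ is torsion-free. The first map in \eqref{factor} is injective. It is
not surjective, because the second has a kernel of order $3$.
\end{proof}

If $p\ne3$ is unramified in $L$, with Frobenius $g$, then $H^1_\ur(\Q_p,Z(1))=Z(1)_g$ by
evaluation at Frobenius. The quotient of $H^1(\Q_p,Z(1))$ by this subgroup is $Z^g$. We
call the image of a class in $Z^g$ its {\em residue}.

\begin{lem}
\label{mult}
Suppose $p\ge5$ is unramified in $L$ with Frobenius $g$, and $a,b\in\Z_p$.
\begin{enumerate}
\item {\rm (Type A.)} Suppose $p\mid b$ and $p\nmid a$. Then $\cL_p(V)$ consists of the
classes with residue in $\alpha_g(Z)$, so $e_p(V)=d_g(V)$. Further, $E[3]$ is unramified
at $p$, and a class in $\cM_p(V)$ is unramified if its image in $\cL_p(V)$ is.
\item {\rm (Type B.)} Suppose $p\nmid b$ and $n=\ord_p(a^3-27b)>0$. If $3\nmid n$, then
$\cL_p(V)=0$, so $e_p(V)=-\dim Z(1)_g$. If $3\mid n$ and $g\in P$, then $\cL_p(V)$
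consists of the unramified classes that vanish in $\beta_g(Z)$, so $e_p(V)=-d_g(V)$.
\end{enumerate}
\end{lem}

\begin{proof}
In case (i) the reduction is split multiplicative of type $I_n$, with $n=3\ord_pb$, and
$(0,0)$ reduces to the node. So the toric submodule $\Z_3(1)\subset T$ maps onto $\mu_3$.
The image of $H^1(\Q_p,\Lambda(1))$ in $H^1(\Q_p,Z(1))$ is the group of classes with
residue in $\alpha_g(Z)$. Conversely, let $I$ be the inertia group. Then $H^1(I,N)$ is an
extension of $\Lambda(-1)$, which has no Frobenius invariants, by the toric part
$\Lambda/n\Lambda$. So a class in $H^1(\Q_p,N)$ restricts to an element of
$(\Lambda/n\Lambda)^g$. This proves the last assertion of (i). If
$(g-1)\lambda=n\lambda_1$, then $(3/\pi)\lambda_1=(g-1)\lambda_2$ for some $\lambda_2$,
and $\lambda-(n\pi/3)\lambda_2\in\Lambda^g$. So the residue lies in $\alpha_g(Z)$.

In case (ii) the reduction has type $I_n$ and $(0,0)$ is toric. So the quotient of $T$ by
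its toric submodule is $\Z_3(\omega)$, and it maps onto $\mu_3$. The connecting map from
$H^1(\Q_p,\Lambda(\omega))=\Lambda(\omega)_g$ to
$H^2(\Q_p,\Lambda(\omega)(1))=\Lambda(\omega)_g$ is the cup product with the Tate
parameter, which is multiplication by $\pm n$. Thus $\cL_p(V)$ is the image in $Z(1)_g$
of the $n$-torsion of $\Lambda(\omega)_g$. Both assertions follow.
\end{proof}

For a prime $v\ne3$, let $E_v$ be the curve $E_{0,1}$ over $\Q_v$. It has good reduction,
and \eqref{ext} splits by \eqref{split}. Let $E_3/\Q_3$ be the canonical lift of an
elliptic curve over $\F_3$ with three points. Its Tate module is the direct sum of a
connected part $T^+$ and an unramified part $T^-$, and $T^-/3T^-$ is trivial. So $E_3$
also has the form $E_{a,b}$.

\begin{lem}
\label{good}
For the curves $E_v$ we have $e_v(V)=0$ if $v\ne3$, and $e_3(V)=\dim Z$. Hence
$e_3(V)+e_\infty(V)=d_c(V)$.
\end{lem}

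\begin{proof}
Suppose $v\ne3$. Then $3^{e_v(V)}=|H^1(\Q_v,N)|/|H^1(\Q_v,N')|$, so we must show that
$N\otimes\Q_3/\Z_3$ and $N'\otimes\Q_3/\Z_3$ have equally many invariants. If inertia
acts through $H$, both numbers are given by the determinant of Frobenius minus $1$ on the
inertia invariants of $N\otimes\Q_3$.

Otherwise $v\equiv1\pmod3$, so the Galois action on $T$ is trivial modulo $3$. Take
invariants under the $H$-part of the decomposition group, and apply Shapiro's lemma. This
reduces us to the case $\Lambda=\O(\chi)$ over a finite extension of $\Q_v$. If $\chi$ is
unramified there, we use the determinant again. If not, let $\zeta\ne1$ generate the
image of inertia. The inertia invariants are $N/(\zeta-1)N$ and $N'/(\zeta-1)N'$. By
\eqref{room} we have $3N\subset(\zeta-1)N'$, so Frobenius acts on both through the scalar
given by $\chi$. The two modules are therefore isomorphic.

For $v=3$, the group $H^1_\f(\Q_3,N)$ consists of the classes whose image in
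$H^1(\Q_3,T^-\otimes\Lambda)$ is torsion \cite[\S2]{greenberg}. So
$\cL_3(V)=H^1(\Q_3,T^+\otimes\Lambda)/\pi$. The $\O$-module $H^1(\Q_3,T^+\otimes\Lambda)$
has rank $\dim Z$, and its $\pi$-torsion is $H^0(\Q_3,Z(1))$. Finally,
$e_\infty(V)=-\dim Z(1)^c=d_c(V)-\dim Z$.
\end{proof}

\begin{lem}
\label{continuity}
Let $E_{a,b}$ be defined over $\Q_v$, with good ordinary reduction if $v=3$. If $(a',b')$
is close enough to $(a,b)$, then the isomorphism $E_{a,b}[3]\cong E_{a',b'}[3]$ that
matches nearby points preserves $\cM_v(V)$. In particular $\cL_v(V)$ is unchanged.
\end{lem}

\begin{proof}
For every $m$ the Galois module $E[3^m]$ is locally constant in $(a,b)$, and so is its
\'etale quotient $T^-/3^m$ when $v=3$. Choose $r$ so that $3^r$ kills $H^2(\Q_v,N)$. If
$v=3$, require also that it kill $H^2(\Q_3,T^+\otimes\Lambda)$ and the torsion of
$H^1(\Q_3,T^-\otimes\Lambda)$. These conditions can be read off from $E[3^{r+1}]$. For
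$m>3r$, the group $\cM_v(V)$ is then the image of $H^1(\Q_v,N/3^m)$, where for $v=3$ we
use only the classes whose image in $H^1(\Q_3,T^-\otimes\Lambda/3^m)$ is killed by $3^r$.
Indeed, such a class lifts to $H^1(\Q_v,N)$ after reduction modulo $3^{m-r}$, and the
lift lies in $H^1_\f(\Q_v,N)+3^{m-3r}H^1(\Q_v,N)$.
\end{proof}

\section{A family of curves with a rational point}
\label{family}

For coprime integers $A,B$, define linear forms in $\x=(u,t)$ by
\begin{gather*}
\ell_1=u,\qquad\ell_2=u+At,\qquad\ell_3=u+Bt,\\
\ell_4=t,\qquad\ell_5=9(A^2-AB+B^2)u+(A+B)^3t.
\end{gather*}
Let $E(\x)=E_{a,b}$ with $a=\ell_1+\ell_2+\ell_3$ and $b=\ell_1\ell_2\ell_3$. This curve
has the point $(-\ell_1\ell_2,\ell_1^2\ell_2)$. Direct computation gives
\begin{gather}
a^3-27b=\ell_4^2\ell_5,\label{disc}\\
(\ell_1:\ell_2:\ell_3)=(-(A+B)^3:(2A-B)^3:(2B-A)^3)\quad\text{at the zero of $\ell_5$.}
\label{cubes}
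\end{gather}

Let $S$ consist of $2$, $3$ and the primes ramified in $L$. For $v\in S$, choose a point
$(x,y)\in E_v(\Q_v)$ with $xy\ne0$. The numbers $-y/x$, $x^2/y$, $-b/x$ have sum $a$ and
product $b$, and they are not all equal. So by weak approximation we can choose $(A:B)$,
and $\x_v\in\Q_v^2$ for $v\in S$, such that the five forms are pairwise nonproportional
and $E(\x_v)$ is close to $E_v$ in the sense of Lemma \ref{continuity}.

Scaling $\x_v$ does not change the curve. We may therefore assume that $\x_v\in\Z_v^2$,
and that the $\ell_4(\x_v)$ all equal the same positive integer composed of primes in
$S$. Put $s_i=\prod_{v\in S}v^{\ord_v\ell_i(\x_v)}$.

Fix a positive integer $M$, whose prime factors are the primes in $S$, such that for
$v\in S$ and $w\mid v$ the group $1+M\Z_v$ consists of norms from the maximal abelian
extension of $L_w$ of exponent $3$. Let $m_i\in(\Z/M\Z)^\times$ be the class of
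$(\ell_i(\x_v)/s_i)_{v\in S}$. Then $m_4=1$.

Let $S'$ be the union of $S$ and the set of primes modulo which two of the forms are
dependent. If $v\ge5$, each form is nonzero modulo $v$, and $\mathbf{P}^1(\F_v)$ has more
than five points. So there is a point of $\Z_v^2$ where all five forms are units. For
$v\in S'-S$, let $\x_v$ be such a point.

We will use the following consequence of the asymptotic formula of Frei, K\"onig and
Tinkov\'a \cite[Theorem 1.4]{FKT}, which builds on the work of Green, Tao and Ziegler.

\begin{thm}[Frei, K\"onig, Tinkov\'a]
\label{patterns}
Let $\psi_1,\ldots,\psi_r:\Z^2\to\Z$ be affine forms whose linear parts are pairwise
nonproportional, and are simultaneously positive somewhere in $\R^2$. For each $i$ let
$K_i$ be a Galois number field, $C_i\subset\Gal(K_i/\Q)$ a conjugacy class, and $f_i$ the
conductor of the maximal abelian subfield of $K_i$. Suppose that:
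\begin{enumerate}
\item no prime divides all values of $\psi_1\cdots\psi_r$,
\item every value of $\psi_i$ is prime to $f_i$, and its class in $(\Z/f_i\Z)^\times$
acts on the maximal abelian subfield of $K_i$ as $C_i$ does.
\end{enumerate}
Then there are $\gg X^2/(\log X)^r$ points of $\Z^2\cap[-X,X]^2$ at which every $\psi_i$
is a prime with Frobenius class $C_i$.
\end{thm}

\section{The first descent}
\label{descent1}

We will take $\ell_i(\x)=c_ip_i$, where $p_i$ is a variable prime and $c_i$ is the
product of $s_i$ and powers of auxiliary primes. The auxiliary primes dividing
$c_1c_2c_3$ form a set $\cA$ and have type A. Those dividing $c_5$ form a set $\cB$ and
have type B. We put $c_4=s_4$. All primes chosen below are distinct and lie outside $S'$.

By Lemma \ref{mult}, the local condition at an auxiliary prime depends only on its type,
its exponent and its Frobenius. The conditions at $v\in S$ are those of $E_v$. So we can
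speak of these conditions before $\x$ is chosen. {\em From now on $V$ runs through the
nontrivial irreducible representations of $G$ over $\Q_3$.}

Fix a cube root of unity, and use it to identify $Z(1)$ with $Z$ as a group. If
$q\notin S$, the value of a cocycle on a generator of inertia at $q$ is its residue, up
to sign. Conjugating and multiplying such generators gives the following.
\begin{equation}
\label{inertia}
\parbox{0.86\textwidth}{For every $r\in\F_3[G]$ there is a product $\gamma$ of inertia
elements above $q$ such that, for all $V$ and all $x\in H^1(\Q,Z(1))$, the value
$x(\gamma)$ is $r$ times the residue of $x$ at $q$.}
\end{equation}

\subsection{The initial primes}
Put $\nu=3\varphi(M)$ and $\tilde G=\Gal(L(\mu_M)/\Q)$. A {\em pair} means two primes
with the same Frobenius class in $\tilde G$. We begin by putting the following primes in
$\cA$.
\begin{itemize}
\item[(A1)] For $i=1,2,3$, a pair congruent to $m_i$ modulo $M$, with exponents $2$ and
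$\nu-1$ in $c_i$.
\item[(A2)] For $i=1,2$ and every $g\in P$, a pair with Frobenius $g$ in $G$, with
exponents $1$ and $\nu-1$ in $c_i$.
\item[(A3)] One prime with Frobenius $c$ in $G$.
\item[(A4)] Primes split in $L$, whose Frobenius elements generate the Galois group of
the maximal abelian extension of $L$ of exponent $3$ unramified outside $S$.
\item[(A5)] Some {\em coordinate primes}. These split in $L$, and lie below a prime of
$L$ with a generator $\varpi$ that is a cube at all places above $S$.
\end{itemize}
The primes in (A3)--(A5) have exponent $\nu$ in $c_3$. We also choose three primes
$r_1,r_2,r_3$ split in $L(\mu_M)$. These do not belong to $\cA$, and serve as temporary
substitutes for $p_1,p_2,p_3$.

For the initial primes of $\cB$ we fix for now only a list $(\bar\sigma_j)_{j\in J}$ of
Frobenius elements in $\tilde G$, and their exponents in $c_5$. Each element of
$\tilde G$ is listed twice, with exponents $1$ and $\nu-1$. The exception is one element
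lying over $m_5$, which has exponents $2$ and $\nu-1$. The list also contains some extra
copies of the identity, with exponent $1$. All these exponents are prime to $3$, and
\begin{equation}
\label{modM}
c_i/s_i\equiv m_i\pmod M\qquad(1\le i\le5).
\end{equation}
Primes added later will have exponent $\nu$, so \eqref{modM} will persist.

Let $U(V)\subset H^1(\Q,Z(1))$ be the Selmer group with the given conditions at $S$ and
at the primes (A1)--(A5), no condition at $r_1,r_2,r_3$, and the unramified condition
elsewhere. Let $n$ be the number of primes in (A4) and (A5), plus $3$, minus the number
of extra copies of the identity. Put
$$
t(V)=(n-2)\dim Z+2\Bigl(d_c(V)+\sum_gd_g(V)-\sum_{h\in\tilde G}\dim Z(1)_h\Bigr),
$$
where $g$ runs through the Frobenius elements of the pairs in (A1) and (A2). We take $n$
even, and so large that $t(V)\ge0$ for all $V$. Then $t(V)=t(V^*)$ is a multiple of
$2[\k:\F_3]$.

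\begin{lem}
\label{dimU}
We have $\dim U(V)-\sum_{j\in J}\dim Z(1)_{\bar\sigma_j}=2\dim Z+h_1+t(V)$.
\end{lem}

\begin{proof}
By the Greenberg-Wiles formula and Lemmas \ref{mult} and \ref{good}, it is enough to show
that the dual Selmer group in $H^1(\Q,Z^\vee)$ has dimension $h_0$. Lemma \ref{forced}(i)
gives the lower bound. A dual class $y$ is unramified outside $S$ and trivial at the
primes (A4), so it comes from $H^1(G,Z^\vee)$. This group is zero if $h_0=0$. If $h_0=1$
it is $\Hom(Q_\xi,\F_3)$, with $y$ corresponding to $g\mapsto\langle\xi,y(g)\rangle$. For
$g\in K_\xi$ we have $\xi\in\alpha_g(Z)$, so the conditions at (A2) force this character
to vanish on $K_\xi$. Since $Q_\xi/K_\xi$ is cyclic, the upper bound follows.
\end{proof}

We can increase the number of coordinate primes without changing $n$. So we may give each
$V$ its own set of $(2\dim Z+h_1+t(V))/[\k:\F_3]$ coordinate primes, these sets being
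disjoint. (Note that $\k=\F_3$ if $h_1=1$.) Let $Y(V)\subset U(V)$ be the $\k$-span of
the classes $\cores_{L/\Q}(\varpi\otimes z_V)$ attached to the coordinate primes of $V$.
The residues of $x\in Y(V)$ at those primes have the form $x_iz_V$, and we call the
$x_i\in\k$ the {\em coordinates} of $x$.

\subsection{The remaining auxiliary primes}
Let $\Delta\subset\Q^\times/(\Q^\times)^3$ be generated by $c_1r_1/c_3r_3$ and
$c_2r_2/c_3r_3$. Because of \eqref{cubes}, we will need $\Delta$ to consist of cubes
modulo every prime in $\cB$. Let $\cG\subset G_\Q$ be the subgroup fixing the real cube
roots of $\Delta$, and put $\Gamma=\cG\cap G_{L(\mu_M)}$. Then $\Gamma$ is normal in
$G_\Q$. Ramification at $r_1$ and $r_2$ shows that $\cG/\Gamma=\tilde G$. Choose lifts
$\sigma_j\in\cG$ of the $\bar\sigma_j$.

Choose cocycles representing the classes in $U(V)$, depending $\k$-linearly on the class,
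and write $\ev_\sigma(x)=x(\sigma)$. For $\gamma\in\Gamma$ we have
$\ev_{\gamma\sigma}=\ev_\gamma+\ev_\sigma$. Let $\cN(V)\subset U(V)$ be the subspace of
classes that vanish on $\Gamma$.

\begin{lem}
\label{invisible}
The map $(\ev_{\sigma_j})_j:\cN(V)\to\bigoplus_jZ(1)_{\bar\sigma_j}$ is injective.
\end{lem}

\begin{proof}
Suppose $x$ is in the kernel. Its restriction to $\cG$ comes from a class in
$H^1(\tilde G,Z(1))$ that vanishes on every cyclic subgroup. The group $\tilde G$ is the
product of a $3$-group and a group of order prime to $3$. So $H^1(\tilde G,Z(1))=0$
unless $Z(1)$ is a permutation module, and in that case Shapiro's lemma identifies it
with a group of characters. Either way, $x$ is trivial on $\cG$.

The restriction of $x$ to $G_{L(\mu_M)}$ lies in
$\Hom_G(\Hom(\Delta,\mu_3),Z(1))=\Delta\otimes Z^G$. Subtract the corresponding Kummer
class, which is also trivial on $\cG$. What remains comes from $\tilde G$ and is trivial
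on $\cG$, so it is zero. Thus $x\in\Delta\otimes Z^G$.

If $Z^G\ne0$, then $W$ is nontrivial and $x=\delta\otimes\sum\xi$ with $\delta\in\Delta$.
Take $g\in Q_\xi-K_\xi$. The orbit $\{\xi\}$ is not active, so
$\sum\xi\notin\alpha_g(Z)$. Hence the valuation of $\delta$ is divisible by $3$ at the
primes (A2) with Frobenius $g$. This holds for both $i=1$ and $i=2$, so $\delta=1$.
\end{proof}

\begin{prop}
\label{realize}
We can enlarge $\cA$ and choose $\cB$ so that the following hold.
\begin{enumerate}
\item The elements of $\Delta$ are cubes modulo every prime in $\cB$.
\item The set $\cB$ contains primes with the Frobenius elements $\bar\sigma_j$ and the
exponents listed above. All other new primes have exponent $\nu$ in $c_3$ or $c_5$, and
the sum of $e_q(V)$ over those primes is zero.
\item Let $Y^+(V)$ be the Selmer group with the given conditions at $S\cup\cA\cup\cB$, no
condition at $r_1,r_2,r_3$, and the unramified condition elsewhere. Then the classes in
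$Y^+(V)$ are unramified at $r_1,r_2,r_3$, and there is a $\k$-linear isomorphism
$Y^+(V)\cong Y(V)$ that preserves the residues at all coordinate primes.
\end{enumerate}
\end{prop}

\begin{proof}
The inertia groups at the coordinate primes lie in $\Gamma$, so $Y(V)\cap\cN(V)=0$. By
Lemmas \ref{dimU} and \ref{invisible}, there is a $\k$-linear map
$$
(\Phi_j)_j:U(V)\longrightarrow\textstyle\bigoplus_jZ(1)_{\bar\sigma_j}
$$
with kernel $Y(V)$ that agrees with $(\ev_{\sigma_j})_j$ on $\cN(V)$.

Finitely many of the maps $\ev_\gamma$, with $\gamma\in\Gamma$, have common kernel
$\cN(V)$ for every $V$. So by Proposition \ref{algebra}, each $\Phi_j-\ev_{\sigma_j}$ is
a linear combination of them with coefficients in $\cR$, simultaneously for all $V$. The
maps $\ev_\gamma$ form an $\F_3[G]$-module, because $\Gamma$ is normal. Taking a direct
sum of regular matrices, we obtain a single regular matrix $C$ with labels
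$g_1,\ldots,g_m$, rows $R_j$ over $\F_3[G]$, and elements
$\gamma_1,\ldots,\gamma_m\in\Gamma$, such that
\begin{equation}
\label{schur}
\Phi_j=\ev_{\sigma_j}-R_jC^{-1}\Psi,\qquad
\Psi=(\ev_{\gamma_1},\ldots,\ev_{\gamma_m})^{\mathrm t}.
\end{equation}

We first realize the columns of $C$. Let $F_i$ be the fixed field of $g_i$. There is a
degree one prime $\p$ of $F_i$, lying over a prime in (A2), whose Frobenius in $L/F_i$ is
$g_i$. Choose a new degree one prime $\q_i=\varpi_i\p$ of $F_i$, with $\varpi_i$
sufficiently close to $1$ at the places above $S$. Then $\q_i$ also has Frobenius $g_i$.
Add the rational prime $q_i$ below it to $\cA$, with exponent $\nu$ in $c_3$. This does
not change $\Delta$.

For $z\in\alpha_{g_i}(Z)$, the class $\cores_{F_i/\Q}(\varpi_i\otimes z)$ is trivial at
$S$, has residues $z$ at $q_i$ and $-z$ at the prime below $\p$, and is unramified
elsewhere. So the effect of the new primes is to replace $U(V)$ by
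$$
U(V)\oplus\textstyle\bigoplus_i\alpha_{g_i}(Z).
$$
The class just written is the image of one fixed class in
$H^1(\Q,\F_3[G/\langle g_i\rangle](1))$ under the map $1\mapsto z$. Fix a cocycle for the
latter. Then for every $\sigma\in G_\Q$, the map $\ev_\sigma$ on $\alpha_{g_i}(Z)$ is
given by an element of $\F_3[G]$ independent of $V$. By \eqref{inertia}, we can make this
element arbitrary by multiplying $\sigma$ by inertia elements above $q_i$. These lie in
$\Gamma$, and they do not affect the other summands.

Next we realize the rows. Modify each $\sigma_j$ in this way, so that for $x\in U(V)$ and
$\mathbf z\in\bigoplus_i\alpha_{g_i}(Z)$ we have
$$
\ev_{\sigma_j}(x,\mathbf z)=\ev_{\sigma_j}(x)+R_j\mathbf z.
$$
Likewise modify each $\gamma_i$ so that $\ev_{\gamma_i}(x,\mathbf z)$ is the $i$-th entry
of $\Psi x+C\mathbf z$. For each $i$, choose $j(i)\in J$ such that $\bar\sigma_{j(i)}$
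restricts to $g_i$ on $L$.

Now apply the Chebotarev theorem in a Galois number field that contains
$L(\mu_M,\Delta^{1/3})$ and splits all these classes. Let $\cB$ consist of primes with
Frobenius $\sigma_j$ and the listed exponents, and of primes with Frobenius
$\gamma_i\sigma_{j(i)}$ and exponent $\nu$. These Frobenius elements lie in $\cG$, which
gives (i). Assertion (ii) follows from Lemma \ref{mult}.

By Lemma \ref{mult}(ii), the first set of primes imposes the conditions
$\ev_{\sigma_j}(x)+R_j\mathbf z=0$ in $Z(1)_{\bar\sigma_j}$. Given these, the second set
imposes $\Psi x+C\mathbf z=0$ in $\bigoplus_i\beta_{g_i}(Z)$. By \eqref{schur},
$$
Y^+(V)=\{(x,-C^{-1}\Psi x):x\in Y(V)\},
$$
and (iii) follows.
\end{proof}

We use (iii) to define coordinates on $Y^+(V)$. Different $V$ have disjoint sets of
coordinate primes, and $z_V$ generates $Z$. So \eqref{inertia} gives the following.
\begin{equation}
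\label{free}
\parbox{0.86\textwidth}{Every family of $\k$-linear maps $Y^+(V)\to Z$, one for each $V$,
has the form $\ev_\gamma$ for a product $\gamma$ of inertia elements above coordinate
primes.}
\end{equation}

\subsection{The variable primes}
Let $L_\cA$ and $L_\cB$ be the maximal abelian extensions of $L$ of exponent $3$
unramified outside $S\cup\cA$ and $S\cup\cB$, respectively. For $q\equiv1\pmod3$, let
$\chi_q$ be a cubic character of conductor $q$, viewed also as a Galois character.

Divide the coordinates of $Y^+(V)$ into three groups, spanning spaces of dimensions
$$
\dim Z,\qquad\dim Z-h_1,\qquad t(V)+2h_1.
$$
Let $\cS(V)\subset Y^+(V)$ be the span of the third group. It has even dimension over
$\k$, and $\dim\cS(V)=\dim\cS(V^*)$.

We claim that there are $\phi_4,\phi_5\in\Gal(L_\cA(\mu_M)/L(\mu_M))$ such that
\begin{gather}
\ker(\ev_{\phi_4})\cap\ker(\ev_{\phi_5})\subset\cS(V)\quad\text{in $Y^+(V)$, for every
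$V$},\label{kernel}\\
\chi_q(\phi_4^2\phi_5)\,\chi_q(c_4^2c_5)=1\quad\text{for every $q\in\cA$ with
$q\equiv1\!\!\pmod3$}.\label{recip}
\end{gather}
Note that $L_\cA$ splits the classes in $Y^+(V)$, by Proposition \ref{realize}(iii). By
\eqref{free}, we can choose $\ev_{\phi_4}$ to be an isomorphism on the first group and
zero on the others. The characters $\chi_q$ remain independent over $L(\mu_M)$, so some
$\phi_5$ satisfies \eqref{recip}.

We may still multiply $\phi_5$ by commutators $[\sigma,\gamma]$, with $\sigma\in G_\Q$
and $\gamma$ as in \eqref{free}. This adds to $\ev_{\phi_5}$ an arbitrary family of
$\k$-linear maps into $IZ(1)=\sum_\sigma(\sigma-1)Z(1)$, a subspace of codimension $h_1$.
Fix a $\k$-linear projection of $Z(1)$ onto $IZ(1)$. We can then arrange that the
projection of $\ev_{\phi_5}$ is an isomorphism on the second group and zero on the
others. This gives \eqref{kernel}.

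We now choose $\x_q\in\Z_q^2$ for $q\in\cA\cup\cB$. Since $q\notin S'$, we can make
$\ord_q\ell_i(\x_q)=\ord_qc_i$ for all $i$. If $q\equiv1\pmod3$, we scale $\x_q$ by a
unit so that
\begin{equation}
\label{cubic}
\chi_q(\ell_i(\x_q)/c_i)=
\begin{cases}
\chi_q(r_i)&\text{if $q\in\cB$ and $i=1,2,3$},\\
\chi_q(\phi_i)&\text{if $q\in\cA$ and $i=4,5$}.
\end{cases}
\end{equation}
For $q\in\cB$ this is possible by \eqref{cubes} and Proposition \ref{realize}(i). For
$q\in\cA$ it is possible by \eqref{recip}, because $\ell_4^2\ell_5\equiv a^3\pmod q$ by
\eqref{disc}.

\begin{defn}
A point $\x\in\Z^2$ is {\em admissible} if it satisfies the following conditions.
\begin{itemize}
\item It lies in a fixed, sufficiently small neighborhood of $\x_v$ for each
$v\in S'\cup\cA\cup\cB$.
\item The $p_i=\ell_i(\x)/c_i$ are distinct primes, different from all those chosen
above.
\item For $i\le3$, the primes $p_i$ and $r_i$ have the same Frobenius class in
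$L_\cB/\Q$.
\item For $i=4,5$, the Frobenius class of $p_i$ in $L_\cA(\mu_M)/\Q$ contains $\phi_i$.
\end{itemize}
\end{defn}

\begin{prop}
\label{first}
There are admissible points with all $p_i$ arbitrarily large. If $\x$ is admissible, then
for the curve $E(\x)$ and every nontrivial $V$ we have
$$
\Sel(V)=\cS(V),\qquad\dim\Sel'(V)=h_0+h_1.
$$
\end{prop}

\begin{proof}
Restrict $\x$ to a congruence class that ensures the first condition, with modulus
supported on $S'\cup\cA\cup\cB$. We apply Theorem \ref{patterns} to the forms
$\ell_i/c_i$. Hypothesis (i) holds by the choice of the $\x_v$ and the discussion in
\S\ref{family}.

By our choice of $M$, the Artin symbol of a positive integer in the maximal abelian
subfield of $L_\cB$ depends only on its class modulo $M$ and on the $\chi_q$ with
$q\in\cB$. The same is true for $L_\cA(\mu_M)$ and $q\in\cA$. We have
$\ell_i(\x)/c_i\equiv1\pmod M$ by \eqref{modM}, so hypothesis (ii) follows from
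\eqref{cubic}. The points where two of the $p_i$ coincide, or where one is bounded, lie
on finitely many lines. This proves the first assertion.

Suppose $\x$ is admissible. Then $p_1,p_2,p_3$ have type A, and $p_4,p_5$ have type B
with exponents $2$ and $1$. All five split in $L$. For $i\le3$, choose primes
$\p_i\mid p_i$ and $\mathfrak r_i\mid r_i$ of $L$ with the same Frobenius in $L_\cB/L$.
By class field theory there is an $\eta_i\in L^\times$ that is a cube at the places above
$S\cup\cB$, and whose divisor is $\p_i-\mathfrak r_i$ modulo $3$.

Let $x\in\Sel(V)$, with residue $z_i$ at $\p_i$. Then
$x-\sum_i\cores_{L/\Q}(\eta_i\otimes z_i)$ lies in $Y^+(V)$ and has residue $z_i$ at
$\mathfrak r_i$. By Proposition \ref{realize}(iii), all the $z_i$ are zero. So
$x\in Y^+(V)$. The conditions at $p_4$ and $p_5$, with \eqref{kernel}, now give
$\Sel(V)\subset\cS(V)$.

By Lemmas \ref{mult} and \ref{good} and Proposition \ref{realize}(ii), we have
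$\sum_ve_v(V)=t(V)$. The sequence \eqref{ext} is ramified at $p_5$, so it does not split
over $L$. Hence \eqref{GW} and Lemma \ref{forced}(ii) give
$$
\dim\Sel(V)=t(V)+h_1-h_0+\dim\Sel'(V^*)\ge t(V)+2h_1=\dim\cS(V).
$$
So equality holds, for every $V$, and both assertions follow.
\end{proof}

\section{Comparing Cassels-Tate pairings}
\label{descent2}

Let $\Omega$ be the extension of $L$ cut out by the classes in all the $\cS(V)$. It is
Galois over $\Q$, and abelian of exponent $3$ over $L$. By Proposition \ref{first}, $p_4$
and $p_5$ split in $\Omega$ whenever $\x$ is admissible. Let $\mathcal V$ contain one
representation from each set $\{V,V^*\}$ with $V$ nontrivial. For
$\gamma,\gamma'\in\Gal(\Omega/L)$, define pairings $\cS(V)\times\cS(V^*)\to\F_3$ by
$$
B_{\gamma,\gamma'}(x,y)=\langle x(\gamma),y(\gamma')\rangle
-\langle x(\gamma'),y(\gamma)\rangle.
$$
These are $\k$-balanced, where $\k$ acts on $Z^\vee$ by transposition. So they are traces
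of $\k$-bilinear pairings, and we can speak of their ranks and determinants over $\k$.

\begin{lem}
\label{forms}
There are finitely many pairs $(\gamma_j,\gamma'_j)$, each generating a subgroup
$(\Z/3\Z)^2$ of $\Gal(\Omega/L)$, with the following property. Write
$B_j=B_{\gamma_j,\gamma'_j}$. Given $\k$-balanced pairings $b_V$ on
$\cS(V)\times\cS(V^*)$ for $V\in\mathcal V$, there are $\lambda_j\in\F_3$ such that
$b_V+\sum_j\lambda_jB_j$ is nondegenerate for every $V\in\mathcal V$.
\end{lem}

\begin{proof}
Fix $V\in\mathcal V$, and number the coordinates of $\cS(V)$ and of $\cS(V^*)$ from $1$
to $2r$. Choose $z,z'\in Z$ and $w,w'\in Z^\vee$ with
$\langle z,w'\rangle\ne0\ne\langle z',w\rangle$. If $V\cong V^*$, we require $w,w'$ to be
the images of $z,z'$ under the resulting isomorphism $Z\cong Z^\vee$. This is possible,
because for fixed $z\ne0$ the excluded $z'$ lie in the union of two proper subgroups.

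For $1\le j\le r$, use \eqref{free} to choose $\gamma_j,\gamma'_j$ with
$$
x(\gamma_j)=x_{2j-1}z,\quad x(\gamma'_j)=x_{2j}z',\quad
y(\gamma_j)=y_{2j-1}w,\quad y(\gamma'_j)=y_{2j}w'
$$
for $x\in\cS(V)$ and $y\in\cS(V^*)$, and with value zero on the classes of all other
representations. Then $B_j$ involves only the coordinates $2j-1$ and $2j$ of $\cS(V)$ and
$\cS(V^*)$, and is nondegenerate on them. So $\det_\k(b_V+\sum_j\lambda_jB_j)$ has degree
at most $2$ in each $\lambda_j$, and the coefficient of $\lambda_1^2\cdots\lambda_r^2$ is
nonzero. Such a polynomial does not vanish on all of $\F_3^r$. Different members of
$\mathcal V$ use different variables, so the lemma follows.
\end{proof}

For each $j$, let $\psi_j,\psi'_j$ be the $\F_3$-valued characters of
$\langle\gamma_j,\gamma'_j\rangle$ dual to $\gamma_j,\gamma'_j$. Their cup product is a
Brauer class of the fixed field of this group. Choose a finite extension $F_j$ of that
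field which splits the class and is linearly disjoint from $\Omega$ over it. (A cyclic
cubic extension with suitable local behavior will do.) On $G_{F_j}$ we then have
\begin{equation}
\label{restrict}
x=x(\gamma_j)\psi_j+x(\gamma'_j)\psi'_j\quad\text{for every $x\in\cS(V)$},\qquad
\psi_j\cup\psi'_j=d\epsilon_j,
\end{equation}
for some continuous cochain $\epsilon_j$. On the common kernel of $\psi_j$ and $\psi'_j$,
the cochain $\epsilon_j$ is a homomorphism. It is nonzero on the commutator $\rho_j$ of
lifts of $\gamma_j$ and $\gamma'_j$ to $G_{F_j}$.

Fix a finite set of primes $\Sigma\supset S'\cup\cA\cup\cB$, and a Galois number field
unramified outside $\Sigma$ that contains $\Omega$ and all the $F_j$, and through which
all the $\epsilon_j$ factor. Let $\m$ be a large power of $\prod_{v\in\Sigma}v$. Then an
algebraic number congruent to $1$ modulo $\m$ has a canonical cube root near $1$ at each
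place above $\Sigma$.

Let $\Omega'$ be the ray class field modulo $\m$ of the Galois number field just fixed.
It is Galois over $\Q$, and contains the ray class fields modulo $\m$ of $\Omega$ and of
the $F_j$. Choose distinct primes $q_j\notin\Sigma$, each with a prime of $\Omega'$ above
it whose Frobenius is $\rho_j$. Since $\rho_j$ is a commutator in $G_{F_j}$, the prime
$q_j$ splits in $\Omega$. For the same reason, the degree one prime of $F_j$ below the
chosen prime has a generator $\theta_j\equiv1\pmod\m$. We have $\N_{F_j/\Q}\theta_j=q_j$.

Let $\Sigma^+\supset\Sigma$ be any finite set of primes, containing the $q_j$, such that
the primes in $\Sigma^+-\Sigma$ split in $\Omega$. We use cochains of the Galois group of
the maximal extension of $\Q$ unramified outside $\Sigma^+$ and infinity. Since all
modules are killed by $3$, the infinite place plays no further role.

For $\Sigma_1\subset\Sigma^+$, let $H^i(\Sigma_1;X)$ be the cohomology relative to the
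decomposition groups at $\Sigma_1$. A class is represented by a cocycle $u$ together with
local cochains $u_v$, for $v\in\Sigma_1$, such that $du_v=u$ on $G_{\Q_v}$. For disjoint
$\Sigma_1$ and $\Sigma_2$ there is a cup product
$$
H^i(\Sigma_1;X)\times H^{i'}(\Sigma_2;X')\longrightarrow
H^{i+i'}(\Sigma_1\cup\Sigma_2;X\otimes X'),
$$
with local cochains $u_v\cup u'$ at $\Sigma_1$ and $(-1)^iu\cup u'_v$ at $\Sigma_2$. The
sum of the local invariants gives a map $\tr:H^3(\Sigma^+;\mu_3)\to\F_3$. The same
definitions apply over finite extensions of $\Q$. Corestriction satisfies the projection
formula and commutes with $\tr$.

A cocycle $x\in\cS(V)$ vanishes on the decomposition groups at $\Sigma^+-\Sigma$. With
zero local cochains it defines a class in $H^1(\Sigma^+-\Sigma;Z(1))$. A $\Sigma^+$-unit
$\theta\equiv1\pmod\m$, with its canonical local cube roots, defines a class
$[\theta]\in H^1(\Sigma;\mu_3)$. Identify $\mu_3\otimes\mu_3$ with $\F_3$, and put
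$$
(\theta,x,y)=\tr([\theta]\cup x\cup y),\qquad x\in\cS(V),\ y\in\cS(V^*).
$$
This is a homomorphism in $\theta$.

\begin{lem}
\label{triple}
\begin{enumerate}
\item If $\theta$ is the norm of a $\Sigma^+$-unit of $\Omega$ that is congruent to $1$
modulo $\m$, then $(\theta,x,y)=0$.
\item We have $(q_j,x,y)=\pm B_j(x,y)$, with a sign depending only on $j$.
\end{enumerate}
\end{lem}

\begin{proof}
By the projection formula we can compute (i) over $\Omega$, where $x$ and $y$ vanish.
Similarly we can compute (ii) over $F_j$, with $\theta_j$ in place of $q_j$.

Drop the index $j$. The cocycles $\psi\cup\psi$, $\psi'\cup\psi'$ and
$\psi\cup\psi'+\psi'\cup\psi$ are the coboundaries of $-\psi^2/2$, $-\psi'^2/2$ and
$-\psi\psi'$. These cochains vanish on the decomposition groups above $\Sigma^+-\Sigma$.
So by \eqref{restrict}, the relative class $x\cup y$ is $B(x,y)$ times the relative class
$\psi\cup\psi'$. Subtracting the coboundary of $\epsilon$, we can represent the latter by
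the zero cocycle with local cochains $-\epsilon$. These are unramified characters. Hence
the trace is
$$
\pm B(x,y)\sum_w\ord_w(\theta)\,\epsilon(\mathrm{Frob}_w)=\pm B(x,y)\,\epsilon(\rho),
$$
where $w$ runs through the primes of $F$ above $\Sigma^+-\Sigma$. Since
$\epsilon(\rho)=\pm1$, this proves (ii).
\end{proof}

Now let $\x$ be admissible, with all $p_i\notin\Sigma$ and with $p_4,p_5\in\Sigma^+$. Put
$E=E(\x)$. By Lemma \ref{mult}(i), $E[3]$ is unramified outside $\Sigma^+$. Choose an
$\F_3$-linear splitting of \eqref{ext}. This gives a cocycle $\kappa$ with values in
$\Hom(\mu_3,\Z/3\Z)\cong\mu_3$, such that the lifts of a cocycle $x$ to $E[3]\otimes Z$
are the pairs $(\eta,x)$ with $d\eta=-\kappa\cup x$.

For $x\in\cS(V)$ and $v\in\Sigma$, choose a local lift $(\eta_v,x)$ whose class lies in
$\cM_v(V)$, depending $\k$-linearly on $x$. For $v\in\Sigma^+-\Sigma$ put $\eta_v=0$.
Then $(\kappa\cup x,(-\eta_v))$ is a class $o(x)\in H^2(\Sigma^+;Z)$. Define the
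Cassels-Tate pairing on $\cS(V)\times\cS(V^*)$ by
$$
\langle x,y\rangle_E=\tr(o(x)\cup y).
$$
It is $\k$-balanced. It does not change when $\Sigma^+$ is enlarged, because all the data
at the added primes are unramified.

\begin{lem}
\label{lift}
If $x$ is in the image of $H^1_\f(\Q,N)$, then $\langle x,y\rangle_E=0$ for every $y$.
\end{lem}

\begin{proof}
In this case $x$ has a global lift $(\eta,x)$ whose class lies in every $\cM_v(V)$. It is
unramified outside $\Sigma^+$, where at $p_1,p_2,p_3$ we use Lemma \ref{mult}(i). So up
to sign $\langle x,y\rangle_E$ is the sum over $v\in\Sigma^+$ of the local Tate pairings
of $\eta-\eta_v$ with $y$. If $v\in\Sigma$, the class of $\eta-\eta_v$ maps into
$\cM_v(V)$, so it lies in $\cL'_v(V)$ and is orthogonal to $y$. At the other primes $y$
is trivial.
\end{proof}

\begin{lem}
\label{compare}
Let $\x^\circ$ and $\x$ be two admissible points as above, with curves $E^\circ$ and $E$.
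Suppose $\x$ is sufficiently close to $\x^\circ$ at every $v\in\Sigma$, and put
$\theta=p_4^2p_5/(p_4^\circ)^2p_5^\circ$. Then the local lifts for $E$ can be chosen so
that
$$
\langle x,y\rangle_E=\langle x,y\rangle_{E^\circ}\pm(\theta,x,y),
$$
with a fixed sign.
\end{lem}

\begin{proof}
For $v\in\Sigma$, the isomorphism $E^\circ[3]\to E[3]$ of Lemma \ref{continuity} is the
identity on both ends of \eqref{ext}. So it is given by an element
$\tau_v\in\Hom(\mu_3,\Z/3\Z)$, with $d\tau_v=\kappa^\circ-\kappa$ on $G_{\Q_v}$. Since it
preserves $\cM_v(V)$, we may take $\eta_v=\eta_v^\circ+\tau_v\cup x$. Then
$o(x)-o^\circ(x)$ is the cup product of
$$
(\kappa-\kappa^\circ,(-\tau_v))\in H^1(\Sigma;\mu_3)
$$
with $x$.

The displayed class is the difference of the torsors of splittings of \eqref{ext} for $E$
and $E^\circ$, trivialized at each $v\in\Sigma$ by matching nearby splittings. By
\eqref{split} and \eqref{disc}, the torsor of splittings is the torsor of cube roots of
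$\ell_4^2\ell_5$, up to a fixed sign, and nearby splittings correspond to nearby cube
roots. So the displayed class is $\pm[\theta]$.
\end{proof}

\section{Proof of Theorem \ref{main}}
\label{proof}

By Proposition \ref{first}, we can choose an admissible point $\x^\circ$ whose primes
$p_i^\circ$ lie outside $\Sigma$. Put $E^\circ=E(\x^\circ)$. By Lemmas \ref{forms} and
\ref{triple}(ii), there are integers $\lambda_j$ such that the pairing
\begin{equation}
\label{target}
\langle x,y\rangle_{E^\circ}\pm\textstyle\sum_j\lambda_j(q_j,x,y),
\end{equation}
with the sign of Lemma \ref{compare}, is nondegenerate for every $V\in\mathcal V$.

Let $K$ be the compositum of $L_\cA(\mu_M)$, $L_\cB$ and $\Omega'$. It is Galois over
$\Q$, and unramified outside $\Sigma$. Let $\phi_i^\circ\in\Gal(K/\Q)$ be a Frobenius
element of $p_i^\circ$. We look for a point $\x$, very close to $\x^\circ$ at the primes
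in $\Sigma$, such that the $p_i=\ell_i(\x)/c_i$ are primes with Frobenius elements
$$
\phi_1^\circ,\quad\phi_2^\circ,\quad\phi_3^\circ,\quad\phi_4^\circ,\quad
\phi_5^\circ\textstyle\prod_j\rho_j^{\lambda_j}.
$$
The $\rho_j$ are commutators, so they act trivially on abelian extensions of $\Q$. Also
$\ell_i(\x)/c_i$ is congruent to $p_i^\circ$ modulo the conductor of the maximal abelian
subfield of $K$. Therefore Theorem \ref{patterns} applies. It gives such points $\x$ with
the $p_i$ distinct and arbitrarily large. The $\rho_j$ are commutators in $G_L$, so they
act trivially on $L_\cA(\mu_M)$. Hence these points are admissible. Let $E=E(\x)$.

The primes $p_4,p_5,p_4^\circ,p_5^\circ$ and $q_j$ all split in $\Omega$. Let $\Sigma^+$
consist of these and $\Sigma$. Comparing Artin symbols in the ray class field of $\Omega$
modulo $\m$, we see that
$$
p_4/p_4^\circ\qquad\text{and}\qquad
p_5\big/\bigl(p_5^\circ\textstyle\prod_jq_j^{\lambda_j}\bigr)
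$$
are norms of $\Sigma^+$-units of $\Omega$ congruent to $1$ modulo $\m$. By Lemmas
\ref{compare} and \ref{triple}(i), the pairing $\langle\ ,\ \rangle_E$ is equal to
\eqref{target}. So it is nondegenerate for every $V\in\mathcal V$.

By Lemma \ref{lift}, the map $H^1_\f(\Q,N)\to\Sel(V)=\cS(V)$ is then zero. Proposition
\ref{first} and Lemma \ref{criterion} show that no nontrivial irreducible representation
of $G$ occurs in $E(L)\otimes\Q_3$. Thus $\rk E(L)=\rk E(\Q)$.

The function $y$ on $E$ has divisor $3(0,0)-3(\infty)$, so it induces a homomorphism
$E(\Q)\to\Q^\times/(\Q^\times)^3$. The images of the points $(0,-b)$ and
$(-\ell_1\ell_2,\ell_1^2\ell_2)$ are $\ell_1\ell_2\ell_3$ and $\ell_1^2\ell_2$. Their
valuations at $p_2$ and $p_3$ show that they are independent. Hence
$\dim E(\Q)/3E(\Q)\ge2$, while $\dim E(\Q)[3]=1$. So $\rk E(\Q)>0$.

Finally, $p_1$ divides the denominator of $j(E)$ and can be arbitrarily large. So we
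obtain infinitely many $j$-invariants. This proves Theorem \ref{main}. A finite nilpotent
group is the product of its Sylow subgroups, so Theorem \ref{nilp} follows. \qed

\end{document}
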